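\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{Corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bd}{\mathbf{d}}

\title{Pointwise normality of self-conformal measures in all real bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Phi$ be a $C^{1+\gamma}$ IFS on $\R$ and let $\beta>1$ be any real number. We show that if some periodic multiplier of $\Phi$ is multiplicatively independent of $\beta$, then almost every point of every self-conformal measure equidistributes under $x\mapsto\beta x \bmod 1$ for the Parry measure. No separation is assumed, and the conclusion survives $C^1$ changes of coordinates. This extends the normality theorem of Algom, Rodriguez Hertz and Wang from integer bases, and its later refinements from Pisot bases, to all real bases. If $\Phi$ is real analytic and not affine, no arithmetic assumption is needed. We also remove the Pisot assumption from the scenery flow criterion of Hochman and Shmerkin, as they asked, and prove Host's equidistribution theorem for every pair of independent real bases.
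\end{abstract}

\section{Introduction}
\subsection{Background}
For a real number $\beta>1$ let
$$T_\beta(x)=\beta x \bmod 1,\qquad x\in\R.$$
This map preserves a unique absolutely continuous probability measure, the \textit{Parry measure} \cite{Ren, Par}. A number is \textit{$\beta$-normal} if its $T_\beta$ orbit equidistributes for the Parry measure, and a measure is \textit{pointwise $\beta$-normal} if almost every point is $\beta$-normal. We write $a\sim b$ if $\ln|a|/\ln|b|\in\mathbb{Q}$.

Fractal measures are expected to be pointwise $\beta$-normal unless their construction resonates with $\beta$. The two general methods for proving this both restrict the base. Algom, Rodriguez Hertz and Wang \cite[Theorem 1.1]{ARW} showed that if the derivative cocycle of a $C^{1+\gamma}$ IFS is aperiodic, then its self-conformal measures are Rajchman and pointwise normal in every \textit{integer} base. Their Fourier analytic proof uses the identity $T_p^n=T_{p^n}$. The geometric method of Hochman and Shmerkin \cite{HS} reaches \textit{Pisot} bases. Its separation assumptions were removed by Algom, Baker and Shmerkin \cite{ABS} for self-similar measures, and by B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW} for self-conformal ones. Whether the Pisot assumption is needed was left open in \cite{HS}, after Theorems 1.2 and 1.10 there. The question is posed again in \cite[Problem 4.2]{Alg} and \cite[Problem 1.2]{Fis}. The purpose of this paper is to show that it is not needed.

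Let $\cA$ be a finite set and let $\Phi=\{f_i\}_{i\in\cA}$ be a family of $C^{1+\gamma}$ self-maps of a compact interval $J$, where $\gamma>0$. We always assume that $0<|f_i'|<1$ on $J$ and that the $f_i$ have no common fixed point, and we call $\Phi$ a $C^{1+\gamma}$ \textit{IFS}. For a non-empty word $w=w_1\cdots w_m$ put $f_w=f_{w_1}\circ\cdots\circ f_{w_m}$. The \textit{multiplier} $\lambda_w$ is the derivative of $f_w$ at its fixed point. Fix $x_0\in J$, and for $\omega\in\cA^{\mathbb{N}}$ let $x_\omega=\lim_m f_{\omega|_m}(x_0)$.

A probability measure $\bP$ on $\cA^{\mathbb{N}}$ is \textit{quasi-Bernoulli} if it charges all cylinders and $\bP[ww']/(\bP[w]\bP[w'])$ is bounded away from $0$ and $\infty$. Its image $\nu$ under $\omega\mapsto x_\omega$ is also called quasi-Bernoulli. When $\bP$ is a product measure, $\nu$ is \textit{self-conformal}. If in addition all $f_i$ are affine, $\nu$ is \textit{self-similar}.

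\subsection{Pointwise normality for self-conformal measures}
\subsubsection{Main Theorem}
\begin{theorem}\label{main}
Let $\nu$ be a quasi-Bernoulli measure for a $C^{1+\gamma}$ IFS $\Phi$, and let $\beta>1$ be real. Suppose that
\begin{equation}\label{nonres}
\text{there is no integer } q\geq1 \text{ such that } |\lambda_w|^q\in\beta^{\Z} \text{ for all words } w.
\end{equation}
Then for every $C^1$ diffeomorphism $g$ of $\R$ and for $g\nu$ almost every $x$:
\begin{enumerate}
\item $x$ is $\beta$-normal.
\item The sequence $\{\beta^nx\}_{n\geq1}$ equidistributes modulo $1$.
\end{enumerate}
\end{theorem}

Condition \eqref{nonres} holds as soon as one multiplier satisfies $\lambda_w\not\sim\beta$. For Pisot $\beta$, Theorem \ref{main} is contained in \cite[Theorem 1.4]{BKPW} and the results of \cite{HS} on which it relies; this is the closest earlier work.

The condition cannot be dropped for any $\beta$. If $k$ is large then the attractor $K$ of $\{\beta^{-k}x,\ \beta^{-k}(x+1)\}$ is a compact null set with $T_\beta^kK\subseteq K$, so it contains no $\beta$-normal number.

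The idea of the proof is as follows. Let $x$ be typical, and let $x'$ be an independent point of the same small piece of $\nu$, of size slightly below $\beta^{-n}$. On average over $n$, the points $T_\beta^nx$ and $T_\beta^nx'$ have the same distribution. For most $n$ they are related by
\begin{equation}\label{idea}
T_\beta^nx'=T_\beta^nx+\beta^{-u}V,
\end{equation}
where $V$ describes the two points inside the rescaled piece, and $u$ is the logarithm of its scale modulo $\ln\beta$, suitably normalized. By \eqref{nonres}, $u$ is uniformly distributed and independent of $V$. Since $u$ produces no entropy as $n$ grows, $L$ digits of $T_\beta^nx$ carry only $o(L)$ information about it. So the right hand side of \eqref{idea} has dimension $1$. Therefore every limit measure of the orbit has maximal entropy, and is the Parry measure.

\subsubsection{Applications and related results}
When \eqref{nonres} fails, non-linearity can take its place. We write $\dim\mu=\inf\{\dim_H E:\mu(E)>0\}$.

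\begin{theorem}\label{nonlinear}
Let $\nu$ be a self-similar measure and let $g$ be a $C^1$ diffeomorphism of $\R$. If the push-forward of $\nu$ by the derivative $g'$ has positive dimension, then $g\nu$ is pointwise $\beta$-normal for every real $\beta>1$.
\end{theorem}

\begin{Corollary}\label{cor}
Let $\nu$ be a self-conformal measure for a $C^{1+\gamma}$ IFS $\Phi$.
\begin{enumerate}
\item Suppose that the numbers $\ln|\lambda_w|$ do not all lie in a discrete subgroup of $\R$. This is the case if the derivative cocycle is aperiodic in the sense of \cite{ARW}. Then every $C^1$ diffeomorphic image of $\nu$ is pointwise $\beta$-normal for every real $\beta>1$.
\item Suppose that $\Phi$ is real analytic and that $\nu$ is not pointwise $\beta$-normal. Then every $f_i$ is affine, with $f_i'\sim\beta$.
\end{enumerate}
\end{Corollary}

Part (1) extends \cite[Theorem 1.1 (2)]{ARW} to all real bases. Theorem \ref{nonlinear} and part (2) should be compared with \cite[Theorems 1.6 and 1.7]{HS}, which treat analytic maps, separated systems and Pisot bases. For integer bases, part (2) also follows from the polynomial Fourier decay proved in \cite{ACWW, BB} and from \cite{ABS}.

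\subsection{Scenery flows and Host's Theorem}
The method is not tied to iterated function systems. Let $\mu$ be a compactly supported probability measure on $\R$. For $x$ in its support, let $\mu_{x,t}$ be the normalized restriction of $\mu$ to $[x-e^{-t},x+e^{-t}]$, mapped to $[-1,1]$ by $x'\mapsto e^t(x'-x)$. One says that $\mu$ \textit{generates} the distribution $P$ if the path $t\mapsto\mu_{x,t}$ equidistributes for $P$ for $\mu$ almost every $x$. Then $P$ is invariant under the scaling semiflow $\zeta\mapsto\zeta_{0,t}$. It is \textit{trivial} if it is concentrated on the measure $\delta_0$.

Put $e(x)=\exp(2\pi ix)$. A number $q$ is an \textit{eigenvalue} of a measure preserving semiflow $(S_t)$ if some non-zero $\Psi\in L^2$ satisfies $\Psi\circ S_t=e(qt)\Psi$ for all $t$.

\begin{theorem}\label{scenery}
Let $\beta>1$ be real, and let $\mu$ generate a non-trivial ergodic distribution. Suppose that no non-zero integer multiple of $1/\ln\beta$ is an eigenvalue of its scaling semiflow. Then both conclusions of Theorem \ref{main} hold for $g\mu$, for every $C^1$ diffeomorphism $g$.
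\end{theorem}

\begin{theorem}\label{host}
Let $\beta,\theta>1$ be real numbers with $\beta\not\sim\theta$, and let $\mu$ be a $T_\theta$-invariant ergodic probability measure of positive entropy. Then $g\mu$ is pointwise $\beta$-normal for every $C^1$ diffeomorphism $g$.
\end{theorem}

\begin{Corollary}\label{rudolph}
Let $\beta\not\sim\theta$, and let $\mu$ be a probability measure invariant under $T_\beta$ and $T_\theta$. If almost all of its $T_\theta$-ergodic components have positive entropy, then $\mu$ is the Parry measure of both $\beta$ and $\theta$.
\end{Corollary}

Theorem \ref{scenery} is \cite[Theorem 1.2 and Corollary 1.3]{HS} without the Pisot assumption. Theorem \ref{host} goes back to Host \cite{Host} for coprime integers. Together with Corollary \ref{rudolph}, it was proved for Pisot $\beta$ and $g\in C^2$ in \cite[Theorem 1.10 and Corollary 1.11]{HS}. That paper also records results of Bertrand-Mathis for Pisot $\theta$ and weak Bernoulli $\mu$. Fishbein \cite{Fis} proved a rigidity statement of the same kind when $\theta$ is an integer and the $\beta$-shift has specification.

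\subsection{Some further remarks}
Several ideas used here come from earlier work. The martingale argument that compares an orbit with magnified pieces of the measure is due to Hochman and Shmerkin \cite{HS}. Averaging over dilations is the mechanism of \cite{Hoc} and \cite{ARW}, and our proof of Theorem \ref{main} (2) follows it. That a zero entropy rotation is almost independent of long blocks of digits is the key to the proofs of Furstenberg's intersection conjecture by Wu \cite{Wu} and Austin \cite{Aus}. Tsujii's estimate \cite{Tsu} was first applied to non-linear images in \cite{ACWW}. What is new is the use of \eqref{idea} to force maximal entropy, its iteration in Lemma \ref{chain}, and the control of the discontinuities of $T_\beta^n$ for arbitrary $\beta$ in Proposition \ref{cuts}.

We do not improve the Fourier decay part of \cite[Theorem 1.1]{ARW}. Nor do we decide which self-similar measures with all ratios $\sim\beta$ are pointwise $\beta$-normal.

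\medskip
\noindent\textbf{Organization.} Section \ref{pre} collects entropy and martingale lemmas, and Section \ref{crit} proves a general criterion for normality. Theorem \ref{main} is proved in Section \ref{pmain}, Theorems \ref{scenery} and \ref{host} in Section \ref{pscen}, Theorem \ref{nonlinear} in Section \ref{pnon}, and the Corollaries in Section \ref{pcor}.

\section{Preliminaries}\label{pre}
From now on $\beta$ is fixed, $T=T_\beta$, and \textit{all logarithms and entropies are to base $\beta$}. We write $H$ for Shannon entropy, $I$ for mutual information, $\sigma$ for the shift, and $X_i^j=(X_i,\dots,X_j)$.

\subsection{Entropy lemmas}
For a bounded real random variable $V$ put $[V]_L=\lfloor\beta^LV\rfloor$. Then $H([V]_L)\leq L+O(1)$, and we define
$$\dim_eV=\liminf_{L\to\infty}\frac{H([V]_L)}{L}.$$

\begin{Lemma}\label{basic}
Let $V,V'$ be bounded.
\begin{enumerate}
\item If $V=V'$ with probability at least $1-\epsilon$, then $H([V]_L\mid[V']_L)\leq\epsilon L+O(1)$. If the laws of $V$ and $V'$ differ by at most $\epsilon$ on every Borel set, then $|\dim_eV-\dim_eV'|\leq\epsilon$.
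\item If $\dim_eV=1$ and the law of $V'$ is absolutely continuous with respect to that of $V$, then $\dim_eV'=1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first claim in (1) is Fano's inequality, and the second follows by coupling. If the density in (2) is at most $1/p$, then $H([V]_L)\leq pH([V']_L)+(1-p)L+O(1)$, which gives the claim. In general, truncate the density and use (1).
\end{proof}

\begin{Lemma}\label{zero}
Let $(X_n,\zeta_n,U_n)_{n\geq0}$ be a stationary process, where $X_n$ takes finitely many values, $\zeta_{n+1}$ is a function of $\zeta_n$, and $U_n$ is real and bounded. Suppose that for each $j$ the process $\lfloor2^jU_n\rfloor$ has zero entropy. Then
$$I(U_0;X_0^{L-1}\mid\zeta_0)=o(L).$$
\end{Lemma}
\begin{proof}
Let $a_L=H(X_0^{L-1}\mid\zeta_0)$ and $a=\limsup a_L/L$. Cut $X_0^{NM-1}$ into $N$ blocks of length $M$, and reveal $\lfloor2^jU_n\rfloor$ for all $n<NM$. For fixed $j$ and $M$, stationarity gives
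$$a_{NM}\leq o(N)+N\cdot H\big(X_0^{M-1}\mid\zeta_0,\lfloor2^jU_0\rfloor\big).$$
Recall that $a_L$ is non-decreasing. Letting $N\to\infty$ and then $j\to\infty$, we get $H(X_0^{M-1}\mid\zeta_0,U_0)\geq Ma$. So $I(U_0;X_0^{M-1}\mid\zeta_0)\leq a_M-Ma\leq o(M)$.
\end{proof}

\begin{Lemma}\label{dilation}
Let $Y,V,s$ be bounded real random variables, where $V\neq0$ almost surely and $s$ has a bounded density. Suppose that for each $L$ some random variable $G_L$ determines $Y$ and $V$ up to $O(\beta^{-L})$, and that $I(s;G_L)=o(L)$. Then $\dim_e(Y+\beta^sV)=1$.
\end{Lemma}
\begin{proof}
Put $Z=Y+\beta^sV$ and fix $\rho>0$. On the event $|V|\geq\rho$, the pair $(G_L,[Z]_L)$ determines $s$ up to $O_\rho(\beta^{-L})$. So, if $p_\rho$ is the probability that $|V|<\rho$, then $H([s]_L\mid G_L,[Z]_L)\leq p_\rho L+O_\rho(1)$. Also $H([s]_L)\geq L-O(1)$. Hence
$$H([Z]_L)\geq H([s]_L\mid G_L)-H([s]_L\mid G_L,[Z]_L)\geq(1-p_\rho)L-o(L).$$
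Now let $\rho\to0$.
\end{proof}

\subsection{Limits and digits}
Let $t\mapsto a_t$ be a measurable path in a compact metric space. A \textit{limit} of $a_t$ is a random variable whose law is the weak-* limit of $\frac1{R_i}\int_0^{R_i}\delta_{a_t}\,dt$, for some $R_i\to\infty$. A sequence is regarded as the path $a_{\lfloor t\rfloor}$. By passing to a subsequence, every limit of $a_t$ extends to a limit of $(a_t,a_t')$, for any other such path $a'_t$. Our paths will be random, and limits are always taken with the sample point fixed. We write $\bE$ for expectation on the original space and $\mathbf{E}$ for expectation in a limit.

For $x\in\R$ let $d_n=\lfloor\beta T^nx\rfloor$ if $n\geq1$, and $d_n=0$ if $n\leq0$. Let $\bd_t=(d_{\lfloor t\rfloor+j})_{j\in\Z}$. A limit $y=(y_j)_{j\in\Z}$ of $\bd_t$ is a stationary process, whose entropy we denote by $h(y)$. For an integer $k\geq0$ put
$$Y_k=\sum_{j\geq0}y_{j-k}\beta^{-j-1}.$$
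This is a continuous function of $y$, whose value at $\bd_t$ is $T^{\lfloor t\rfloor-k}x$ when $t\geq k+1$. The block $y_{-k}^{L-1}$ determines $Y_k$ up to $O(\beta^{-L})$, so
\begin{equation}\label{dimh}
\dim_eY_k\leq h(y).
\end{equation}

The law of $y$ is an invariant measure on the $\beta$-shift, the subshift generated by the digit sequences of $T$. This subshift has topological entropy $1$ in our units. It has a unique measure of maximal entropy, and under that measure $Y_0$ has the Parry distribution \cite{Ren, Par, Hof}. Therefore:
\begin{equation}\label{mme}
\text{if } h(y)=1 \text{ for every limit } y \text{ of } \bd_t, \text{ then } x \text{ is } \beta\text{-normal.}
\end{equation}

\subsection{The martingale lemma}
Let $(\cF_t)_{t\geq0}$ be a filtration. All processes below are jointly measurable. A uniformly bounded process $Z_t$ is \textit{almost adapted} if for every $\epsilon>0$ there is $\ell$ such that each $Z_t$ is everywhere within $\epsilon$ of an $\cF_{t+\ell}$-measurable variable. The following is a form of the argument in \cite[Section 2]{HS}.

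\begin{Lemma}\label{mart}
If $Z_t$ is almost adapted, then $\frac1R\int_0^R\big(Z_t-\bE(Z_t\mid\cF_t)\big)\,dt\to0$ almost surely.
\end{Lemma}
\begin{proof}
We may assume that $Z_t$ is $\cF_{t+\ell}$-measurable. Then the integrands at times more than $\ell$ apart are orthogonal, so the average has second moment $O(1/R)$. Thus it tends to $0$ almost surely along the squares, and hence, by boundedness, along all $R$.
\end{proof}

\section{A criterion for pointwise normality}\label{crit}
\begin{Definition}
A \emph{localization} of a bounded real random variable $x$ is a filtration $(\cF_t)_{t\geq0}$ together with decreasing $\cF_t$-measurable compact intervals $Q_t\ni x$, such that $|Q_t|\leq C_0\beta^{-t}$ for a constant $C_0$. Let $\tau_t$ be the image under $x'\mapsto\beta^t(x'-x)$ of the conditional law of $x$ given $\cF_t$. The localization is \emph{non-atomic} if, almost surely, every limit of $\tau_t$ takes its values in the non-atomic measures.
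\end{Definition}

If $g$ is a $C^1$ diffeomorphism, then the intervals $g(Q_t)$ localize $g(x)$. The corresponding measures are the dilates of $\tau_t$ by $g'(x)$, up to an error that tends to $0$ in the weak-* topology.

\subsection{The discontinuities of $T^n$}
A point $v\in\R$ has \textit{level} $j$ if $j$ is the least positive integer with $T^jv=0$. The points of level at most $n$ form a locally finite set. The map $T^n$ is right continuous, and is affine with slope $\beta^n$ on every interval avoiding this set.

Distinct points of the \textit{same} level $j$ are at distance at least $\beta^{-j}$. This is clear for $j=1$. If $v$ has level $j\geq2$, let $v_0$ be the last point before $v$ of level less than $j$. Then $T^{j-1}v'=\beta^{j-1}(v'-v_0)$ on $[v_0,v]$. So the points of level $j$ in $[v_0,v]$ have the form $v_0+i\beta^{-j}$ with $i\geq1$, and none of them lies in $(v-\beta^{-j},v)$.

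Points of different levels may cluster, and the next Proposition shows that a typical $x$ rarely sees this. For an integer $k\geq1$, call $t$ \textit{$k$-bad} if $Q_t$ contains a point of level at most $t-k$, and \textit{$k$-good} otherwise. Let $\epsilon_k$ be the upper density of the set of $k$-bad times.

\begin{Proposition}\label{cuts}
For a non-atomic localization, $\epsilon_k\to0$ almost surely.
\end{Proposition}
\begin{proof}
Let $A_\ell(\tau)$ be the largest $\tau$-mass of a closed interval of length $2C_0\beta^{-\ell}$, and put
$$\alpha_\ell=\limsup_{R\to\infty}\frac1R\int_0^RA_\ell(\tau_t)\,dt.$$
Then $\alpha_\ell\to0$ almost surely. Indeed, otherwise there are $c>0$ and $R_i\to\infty$ such that the average of $A_i(\tau_t)$ over $[0,R_i]$ exceeds $c$. The functions $A_\ell$ are upper semicontinuous and decrease with $\ell$. So a limit $\tau$ along a subsequence of $R_i$ has $\mathbf{E}A_\ell(\tau)\geq c$ for all $\ell$, and has an atom with positive probability.

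If $v$ is an $\cF_t$-measurable point, then
\begin{equation}\label{stay}
\bP(v\in Q_{t+\ell}\mid\cF_t)\leq A_\ell(\tau_t).
\end{equation}
Call a point of level $j$ \textit{persistent} if it lies in $Q_{j+k}$. Let $Z_t$ be the number of points of level $\lceil t\rceil$ in $Q_{t+k}$. The interval $Q_t$ contains at most $C_1=C_0\beta+1$ points of that level, so $\bE(Z_t\mid\cF_t)\leq C_1A_k(\tau_t)$ by \eqref{stay}. A persistent point of level $j$ is counted by $Z_t$ for all $t\in(j-1,j]$. By Lemma \ref{mart}, there are at most $(C_1\alpha_k+o(1))R$ persistent points of level at most $R$.

For a $k$-bad time $t$, let $v_t$ be the leftmost point of $Q_t$ of level at most $t-k$. It is $\cF_t$-measurable and persistent. By \eqref{stay} and Lemma \ref{mart}, the $k$-bad times with $v_t\in Q_{t+\ell}$ have upper density at most $\alpha_\ell$. At the other $k$-bad times $v_t\in Q_t\setminus Q_{t+\ell}$, and a given point lies in $Q_t\setminus Q_{t+\ell}$ for a set of times of length at most $\ell$. Therefore
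$$\epsilon_k\leq\alpha_\ell+\ell\,C_1\alpha_k.$$
Let $k\to\infty$ and then $\ell\to\infty$.
\end{proof}

\subsection{Resampling}
We write $\{t\}$ for the fractional part of $t$.

\begin{Proposition}\label{resample}
For a non-atomic localization the following holds almost surely. Let $(y,u,\tau)$ be any limit of $(\bd_t,\{t\},\tau_t)$, and let $W$ have conditional law $\tau$ given $(y,u,\tau)$. If
$$\dim_e\big(Y_k+\beta^{-k-u}W\big)=1\quad\text{for all }k\geq1,$$
then $h(y)=1$.
\end{Proposition}
\begin{proof}
Let $\psi:\R\to[0,1]$ be continuous with compact support, and write $n=\lfloor t\rfloor-k$ for $t\geq k+1$. Let $Z_t=\psi(T^nx)$ if $t$ is $k$-good, and $Z_t=0$ otherwise. At a $k$-good time, $T^n$ is affine on $Q_t$ with slope $\beta^n$. So $Z_t$ is almost adapted, and at such times
$$\bE(Z_t\mid\cF_t)=\int\psi\big(T^nx+\beta^{-k-\{t\}}w\big)\,d\tau_t(w).$$
Apply Lemma \ref{mart} to a countable dense family of functions $\psi$. Almost surely, for all $k$, all $\psi$ and all limits,
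$$\big|\mathbf{E}\psi(Y_k)-\mathbf{E}\psi(Y_k+\beta^{-k-u}W)\big|\leq\epsilon_k.$$
So the two laws differ by at most $\epsilon_k$ on every Borel set. By \eqref{dimh} and Lemma \ref{basic} (1), $h(y)\geq1-\epsilon_k$. Now apply Proposition \ref{cuts}.
\end{proof}

\subsection{The criterion}
\begin{theorem}\label{criterion}
Let $x$ be a random variable with a localization. Let $(S_r)_{r\geq0}$ be a Borel semiflow on a Borel subset of a compact metric space, preserving a probability measure $P$. Suppose that each $S_r$ is continuous at $P$ almost every point, and that no non-zero integer is an eigenvalue. Let $\zeta_t=S_t\zeta_0$ be a random orbit such that, almost surely:
\begin{enumerate}
\item[(a)] $\zeta_t$ equidistributes for $P$.
\item[(b)] For every limit $(\zeta,\tau)$ of $(\zeta_t,\tau_t)$ there is a measurable family of probability measures $\chi_\zeta$ on a bounded interval such that, with probability one, $\chi_\zeta$ is non-atomic and $\tau\ll\chi_\zeta$.
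\end{enumerate}
Then for every $C^1$ diffeomorphism $g$, almost surely $g(x)$ is $\beta$-normal and $\{\beta^ng(x)\}_{n\geq1}$ equidistributes modulo $1$.
\end{theorem}
\begin{proof}
The hypotheses pass to $g(x)$, after dilating $\chi_\zeta$ by the constant $g'(x)$. So we may assume that $g$ is the identity. By (b) the localization is non-atomic. Let $(y,u,\zeta,\tau)$ be a limit of $(\bd_t,\{t\},\zeta_t,\tau_t)$. Then $u$ is uniform on $[0,1]$ and $\zeta$ has law $P$. Shifting time, and using almost everywhere continuity, we see that $(\sigma y,u,S_1\zeta)$ has the law of $(y,u,\zeta)$, and that $(\{u+r\},S_r\zeta)$ has the law of $(u,\zeta)$.

\medskip\noindent\textit{Step 1: $u$ is independent of $\zeta$.} For a non-zero integer $q$ let $\Psi(\zeta)=\mathbf{E}(e(qu)\mid\zeta)$. By invariance,
$$\Psi(S_r\zeta)=e(qr)\,\mathbf{E}\big(\Psi(\zeta)\mid S_r\zeta\big).$$
Since $\Psi\circ S_r$ and $\Psi$ have the same $L^2$ norm, this forces $\Psi\circ S_r=e(qr)\Psi$. Hence $\Psi=0$, as required.

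\medskip\noindent\textit{Step 2: normality.} Given $(y,u,\zeta,\tau)$, draw $V$ with law $\chi_\zeta$ and $W$ with law $\tau$. Fix $k$, and put $G_L=(\zeta,V,y_{-k}^{L-1})$. Given $\zeta$, the variable $V$ is independent of $(y,u)$. So by Step 1,
$$I(u;G_L)=I(u;y_{-k}^{L-1}\mid\zeta).$$
This is $o(L)$, by Lemma \ref{zero} applied to the process $(y_{n-k},S_n\zeta,u)$. Lemma \ref{dilation} now gives $\dim_e(Y_k+\beta^{-k-u}V)=1$. By (b), the law of $(y,u,W)$ is absolutely continuous with respect to that of $(y,u,V)$. So $\dim_e(Y_k+\beta^{-k-u}W)=1$ by Lemma \ref{basic} (2). By Proposition \ref{resample} and \eqref{mme}, $x$ is $\beta$-normal.

\medskip\noindent\textit{Step 3: equidistribution modulo $1$.} Fix a non-zero integer $q$, and let $A$ be the limit superior of $|\frac1N\sum_{n\leq N}e(q\beta^nx)|$. Take the limit above along a sequence that realizes $A$. For each $k$ the process $e(q\beta^{\lfloor t\rfloor+k}x)$ is almost adapted, and its conditional expectation given $\cF_t$ has modulus $|\int e(q\beta^{k-\{t\}}w)\,d\tau_t(w)|$. By Lemma \ref{mart} and Cauchy--Schwarz,
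$$A^2\leq\mathbf{E}\,e\big(q\beta^k\cdot\beta^{-u}(W-W')\big),$$
where $W'$ is a conditionally independent copy of $W$. Let $V'$ be such a copy of $V$. Since $V-V'\neq0$ is independent of $u$, the law of $\beta^{-u}(V-V')$ is absolutely continuous. By (b), so is the law of $\beta^{-u}(W-W')$. Letting $k\to\infty$, the Riemann--Lebesgue Lemma gives $A=0$, and Weyl's criterion applies.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pmain}
\subsection{Some reductions}
The measures $\sigma^j\bP$ are all comparable to $\bP$, with a uniform constant. So a limit of their averages is an invariant quasi-Bernoulli measure equivalent to $\bP$, and we replace $\bP$ by it. It is ergodic: the quasi-Bernoulli property bounds from below, uniformly, the relative measure in every cylinder of an invariant set of positive measure. We extend $\bP$ to $\cA^{\Z}$, and call $(\omega_j)_{j\leq0}$ the \textit{past} of $\omega$. The point $x_\omega$ is still defined by $\omega_1,\omega_2,\dots$, and its conditional law given the past is at most $C\nu$.

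The measure $\nu$ is non-atomic. Indeed, there are words $w,w'$ of a common length $N$ such that $f_w(J)$ and $f_{w'}(J)$ are disjoint. For any point $v$ and any word $a$, one of $f_{aw}(J)$ and $f_{aw'}(J)$ misses $v$. So $\bP(v\in f_{\omega|_{jN}}(J))$ decays geometrically in $j$.

\subsection{Linearization}
We use the standard linearizing maps associated with the past; see \cite{BF}. Let $h_j=f_{\omega_{-j}}\circ\cdots\circ f_{\omega_0}$, and put
$$\phi_\omega=\lim_{j\to\infty}\frac{h_j-h_j(x_0)}{h_j'(x_0)}.$$
The function $\log(h_j'(z)/h_j'(x_0))$ is a partial sum of a series. Its $i$-th term is the difference of the values of $\log|f'_{\omega_{-i}}|$ at two points at exponentially small distance, and so is exponentially small. Hence the limit exists in $C^1(J)$, uniformly in $\omega$. It depends only on the past, and $\log\phi_\omega'(z)$ is bounded and continuous in $(\omega,z)$. Replacing $h_j$ by $h_j\circ f_{\omega|_m}$, we obtain
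\begin{equation}\label{lin}
\phi_\omega\circ f_{\omega|_m}=\phi_\omega(f_{\omega|_m}(x_0))+(\phi_\omega\circ f_{\omega|_m})'(x_0)\cdot\phi_{\sigma^m\omega}.
\end{equation}
Put $c_m(\omega)=-\log|(\phi_\omega\circ f_{\omega|_m})'(x_0)|$ and $c=c_1$. By \eqref{lin}, $c_m=\sum_{j<m}c\circ\sigma^j$. Also $c_m$ depends only on $(\omega_j)_{j\leq m}$, and $c_N>0$ everywhere for large $N$. Replacing $\Phi$ by $\{f_w\}_{w\in\cA^N}$ preserves $\nu$ and \eqref{nonres}, so we may assume that $c>0$.

Let $(S_r)$ be the suspension flow on $\{(\omega,v):0\leq v<c(\omega)\}$, and let $P$ be the normalized product of $\bP$ and Lebesgue measure. Each $S_r$ is continuous at $P$ almost every point. The next Lemma is a Liv\v{s}ic type argument.

\begin{Lemma}\label{livsic}
No non-zero integer is an eigenvalue of $(S_r)$.
\end{Lemma}
\begin{proof}
If $q$ is such an eigenvalue, then there is a measurable $F$ on $\cA^{\Z}$ with $F\circ\sigma=e(qc)F$. By ergodicity we may assume $|F|=1$. For a word $a$, let $\omega^a$ be obtained from $\omega$ by inserting $a$ after $\omega_0$, keeping the past in place. By the quasi-Bernoulli property, the law of $\omega^a$ is at most $C_a\bP$. Approximating $F$ by continuous functions, we see that for any two words $a,a'$ both
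$$F(\sigma^{-n}\omega^a)-F(\sigma^{-n}\omega^{a'})\quad\text{and}\quad F(\sigma^{n+|a|}\omega^a)-F(\sigma^{n+|a'|}\omega^{a'})$$
tend to $0$ in probability as $n\to\infty$. The sum $c_n(\sigma^{-n}\omega^a)$ does not depend on $a$. So the equation for $F$ shows that $e(q\Delta_n)\to1$ in probability, where
$$\Delta_n=c_{n+|a'|}(\omega^{a'})-c_{n+|a|}(\omega^a).$$
Take $a=w^j$ and $a'=w^{j+1}$. With $p=f_a(f_{\omega|_n}(x_0))$, the chain rule gives
$$\Delta_n=-\log|f_w'(p)|-\log\phi_\omega'(f_w(p))+\log\phi_\omega'(p).$$
As $j\to\infty$, the point $p$ tends to the fixed point of $f_w$, so $\Delta_n\to-\log|\lambda_w|$ uniformly in $n$ and $\omega$. Therefore $q\log|\lambda_w|\in\Z$ for every $w$, contradicting \eqref{nonres}.
\end{proof}

\subsection{Conclusion of the proof}
Let $x=x_\omega$, and let $m=m(t)$ be the least integer with $c_m(\omega)>t$. Let $\cF_t$ be generated by the past and the word $\omega|_{m(t)}$, and let $Q_t=f_{\omega|_{m(t)}}(J)$. By \eqref{lin} this is a localization. The orbit $\zeta_t=S_t(\omega,0)$ equidistributes for $P$ almost surely, by the ergodic theorem.

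Write $\zeta_t=(\omega',v)$, so that $\sigma\omega'=\sigma^m\omega$ and $v-c(\omega')=t-c_m(\omega)$. Let $b=1/\phi_\omega'(x)$. By \eqref{lin} and the mean value theorem, uniformly in $z\in J$,
\begin{equation}\label{piece}
\beta^t\big(f_{\omega|_m}(z)-x\big)=\pm\, b\,\beta^{v-c(\omega')}\big(\phi_{\sigma\omega'}(z)-\phi_{\sigma\omega'}(x_{\sigma\omega'})\big)+o(1),
\end{equation}
with a sign that does not depend on $z$. Let $\chi_{(\omega',v)}$ be the law of the main term in \eqref{piece}, when $z$ has law $\nu$ and the sign is an independent fair coin. This measure is non-atomic and depends continuously on $(\omega',v)$. The conditional law of $x$ given $\cF_t$ is at most $C\cdot f_{\omega|_m}\nu$. Hence every limit $(\zeta,\tau)$ satisfies $\tau\leq2C\chi_\zeta$. By Lemma \ref{livsic}, Theorem \ref{criterion} applies, and Theorem \ref{main} is proved. \hfill$\Box$

\section{Proofs of Theorems \ref{scenery} and \ref{host}}\label{pscen}
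\subsection{Proof of Theorem \ref{scenery}}
Let $x$ have law $\mu$. Put $S_r\zeta=\zeta_{0,r\ln\beta}$ and $\zeta_t=\mu_{x,t\ln\beta}$. By assumption $\zeta_t$ equidistributes for the generated distribution $P$, and $(S_r)$ has no non-zero integer eigenvalue.

By \cite[Theorem 1.7]{Hoc10}, $P$ is a fractal distribution. This includes the following facts. It is invariant, and gives full mass to measures whose support contains $0$. Moreover, if an invariant set has full $P$ measure, then for $P$ almost every $\zeta$ and $\zeta$ almost every $v\in(-1,1)$ it contains $\zeta_{v,t}$ for large $t$.

If $\zeta$ has an atom at $0$ then $S_r\zeta\to\delta_0$. By recurrence, ergodicity and non-triviality, such $\zeta$ form a $P$ null set. By the last fact above, $P$ almost every $\zeta$ has no atoms in $(-1,1)$, and by invariance it has none at $\pm1$. In particular, each $S_r$ is continuous at $P$ almost every point.

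By Borel's theorem and Fubini, there is $a\in\R$ such that $x-a$ is $2$-normal almost surely. Let $j=j(t)$ be the least integer with $2^{-j}\leq\beta^{-t}$. Let $\cF_t$ be generated by the partition into the intervals $a+2^{-j}[i,i+1)$, $i\in\Z$, and let $Q_t$ be the closure of the one containing $x$. Then $Q_t\subseteq[x-\beta^{-t},x+\beta^{-t}]$.

Fix $\rho>0$. By $2$-normality, $Q_t$ contains the $\rho\beta^{-t}$ neighbourhood of $x$ outside a set of times of upper density at most $4\rho$. When it does,
$$\zeta_t\big((-\rho,\rho)\big)\cdot\tau_t\leq\zeta_t.$$
This is a closed condition on $(\zeta_t,\tau_t)$, so it holds in every limit with probability at least $1-4\rho$. Since $0$ is in the support of $\zeta$ and $\rho$ is arbitrary, $\tau\ll\zeta$ almost surely. Theorem \ref{criterion} applies with $\chi_\zeta=\zeta$. \hfill$\Box$

\subsection{Proof of Theorem \ref{host}}
Here the scaling flow may have integer eigenvalues, so we verify the hypothesis of Proposition \ref{resample} directly. Let $\omega=(\omega_j)_{j\in\Z}$ be the stationary process of $\theta$-digits of $\mu$, so that $x_\omega=\sum_{j\geq1}\omega_j\theta^{-j}$ has law $\mu$. This is the coding map of the affine maps $f_i(z)=(z+i)/\theta$, $0\leq i\leq\lceil\theta\rceil$, on $J=[0,\lceil\theta\rceil/(\theta-1)]$.

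Let $\kappa_\omega$ be the conditional law of $x_\omega$ given the past. It is almost surely non-atomic. Indeed, $x_\omega$ determines its digits, and by the ergodic theorem and positive entropy the conditional probability of $\omega|_m$ given the past decays exponentially.

Put $\ell=\log\theta\notin\mathbb{Q}$, $m(t)=\lfloor t/\ell\rfloor$ and $v_t=t-m(t)\ell$. Localize $x=g(x_\omega)$ by letting $\cF_t$ be generated by $(\omega_j)_{j\leq m(t)}$, and $Q_t=g(f_{\omega|_{m(t)}}(J))$. Fix a typical sample point and let $b=g'(x_\omega)$. Consider a limit of
$$\big(\bd_t,\ \{t\},\ v_t,\ \sigma^{m(t)}\omega,\ \kappa_{\sigma^{m(t)}\omega},\ \tau_t\big),$$
which we denote by $(y,u,v,\eta,\kappa,\tau)$. By the ergodic theorem, $\eta$ has the law of $\omega$ and $\kappa=\kappa_\eta$. Since $\ell$ is irrational, $(u,v)$ is uniform on $[0,1]\times[0,\ell]$. Finally, $\tau$ is the image of $\kappa_\eta$ under $z\mapsto b\beta^v(z-x_\eta)$. In particular the localization is non-atomic.

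Given all these variables, draw $\eta'$ from the conditional law of the digit process given the past of $\eta$. In Proposition \ref{resample} we may take $W=b\beta^v(x_{\eta'}-x_\eta)$. Then
$$Y_k+\beta^{-k-u}W=Y_k+\beta^{v-u}V,\qquad\text{where } V=b\beta^{-k}(x_{\eta'}-x_\eta)\neq0\text{ almost surely.}$$
Let $m_n=\lfloor(v+n)/\ell\rfloor$, and define
$$X_n=\big(y_n,\ \eta_{m_n+1}\cdots\eta_{m_{n+1}}\big),\qquad U_n=v+n-m_n\ell-u.$$
The process $(X_n,U_n)$ is stationary, because its shift corresponds to $t\mapsto t+1$. The process $U_n$ is a factor of a rotation. So Lemma \ref{zero} gives $I(U_0;X_0^{L-1})=o(L)$.

Put $M=\lceil L/\ell\rceil$. The variable $G_L=(y_{-k}^{-1},X_0^{L-1},\eta'|_M)$ determines $Y_k$ and $V$ up to $O(\beta^{-L})$. Moreover,
$$I(U_0;\eta'|_M\mid X_0^{L-1})\leq H(\eta'|_M)-H(\eta'|_M\mid y,u,v,\eta)=H(\eta|_M)-H\big(\eta|_M\mid(\eta_j)_{j\leq0}\big)=o(L).$$
So $I(U_0;G_L)=o(L)$, and $U_0=v-u$ has a bounded density. Lemma \ref{dilation} gives $\dim_e(Y_k+\beta^{-k-u}W)=1$. Proposition \ref{resample} and \eqref{mme} complete the proof. \hfill$\Box$

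\section{Proof of Theorem \ref{nonlinear}}\label{pnon}
\subsection{Iterated resampling}
The dilation now has only positive dimension, and we compensate by resampling many times. We use Tsujii's theorem \cite{Tsu}, as stated in \cite[Section 2.2]{ACWW}: if $\nu$ is a non-atomic self-similar measure and $\epsilon>0$, then there is $c>0$ such that for all large $R$ the set $\{|\xi|\leq R:|\widehat\nu(\xi)|\geq R^{-c}\}$ has Lebesgue measure at most $R^\epsilon$. It follows that for $j\geq1/c$,
\begin{equation}\label{tsujii}
\int_{-R}^R|\widehat\nu(\xi)|^j\,d\xi=O(R^\epsilon).
\end{equation}

\begin{Lemma}\label{chain}
Let $\nu$ be self-similar and let $\alpha,\delta\in(0,1)$. There is $\epsilon\in(0,\delta)$ with the following property. Let $a,B,z$ be bounded real random variables, where $z$ has law $\nu$ and is independent of $(a,B)$. Suppose that the law of $B$ gives mass $O(\rho^\alpha)$ to intervals of length $\rho$. Put $Y=a+Bz$. If $I(B;[Y]_L,[z]_L)\leq\epsilon L$ for all large $L$, then $\dim_eY\geq1-\delta$.
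\end{Lemma}
\begin{proof}
Choose $j$ so that \eqref{tsujii} holds with exponent $\delta/8$. Let $z_1,\dots,z_j$ be independent with law $\nu$, and let $b_1,\dots,b_j$ be bounded numbers with $|b_i|\geq\beta^{-\delta L/8}$. By Esseen's concentration inequality, H\"older's inequality and \eqref{tsujii}, the probability that $\sum b_iz_i$ lies in a given interval of length $\beta^{-L}$ is
\begin{equation}\label{flat}
O\Big(\beta^{-L}\int_{|\xi|\leq\beta^L}\prod_{i=1}^j|\widehat\nu(b_i\xi)|\,d\xi\Big)=O\big(\beta^{-(1-\delta/4)L}\big).
\end{equation}
Take $\epsilon=\alpha\delta^2/(32(j+1))$, and suppose that $H([Y]_L)\leq(1-\delta)L$ for arbitrarily large $L$. Let $N$ be the set of values that $[Y]_L$ takes with probability at least $\beta^{-(1-\delta/2)L}$. Then $|N|\leq\beta^{(1-\delta/2)L}$, and by Markov's inequality $[Y]_L\in N$ with probability at least $\delta/2$.

We construct a chain, starting from a copy $(Y_0,z_0)$ of $(Y,z)$. At step $i$, draw $(a_i,B_i)$ from the law of $(a,B)$ conditioned on
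$$([Y]_L,[z]_L)=([Y_{i-1}]_L,[z_{i-1}]_L).$$
Then draw $z_i$ independently with law $\nu$, and put $Y_i=a_i+B_iz_i$. By induction $(a_i,B_i,z_i)$ has the law of $(a,B,z)$. Also $Y_{i-1}=a_i+B_iz_{i-1}+O(\beta^{-L})$. Hence, for a constant $C$ independent of $L$,
$$|Y_{j+1}-\Sigma|\leq C\beta^{-L},\qquad\text{where }\Sigma=Y_0+\sum_{i=1}^{j+1}B_i(z_i-z_{i-1}).$$

Let $\mathbf{Q}$ be the joint law of $(Y_0,z_0),B_1,z_1,\dots,B_{j+1},z_{j+1}$, and let $\mathbf{Q}'$ be the product of the laws of these variables, the pair $(Y_0,z_0)$ counting as one. Each $z_i$ is independent of its predecessors, and each $B_i$ depends on its predecessors only through $([Y_{i-1}]_L,[z_{i-1}]_L)$. By the chain rule for relative entropy,
\begin{equation}\label{kl}
D(\mathbf{Q}\,\|\,\mathbf{Q}')\leq(j+1)\,I(B;[Y]_L,[z]_L)\leq\alpha\delta^2L/32.
\end{equation}

Let $E$ be the event that $\Sigma$ is within $(C+1)\beta^{-L}$ of $\beta^{-L}N$. Since $Y_{j+1}$ has the law of $Y$, we have $\mathbf{Q}(E)\geq\delta/2$. For $1\leq i\leq j$ the coefficient of $z_i$ in $\Sigma$ is $B_i-B_{i+1}$. Under $\mathbf{Q}'$, all these coefficients have modulus at least $\beta^{-\delta L/8}$ outside an event of probability $O(\beta^{-\alpha\delta L/8})$. Conditioning on everything except $z_1,\dots,z_j$ and using \eqref{flat}, we get
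$$\mathbf{Q}'(E)=O\big(\beta^{-\alpha\delta L/8}+|N|\,\beta^{-(1-\delta/4)L}\big)=O\big(\beta^{-\alpha\delta L/8}\big).$$
Therefore
$$D(\mathbf{Q}\,\|\,\mathbf{Q}')\geq\mathbf{Q}(E)\log\frac1{\mathbf{Q}'(E)}-\log2\geq\alpha\delta^2L/16-O(1).$$
This contradicts \eqref{kl} for large $L$.
\end{proof}

\subsection{Conclusion of the proof}
After a translation we may assume $0\in J$. Write $r_w=f_w'$, $x=g(x_\omega)$ and $b=g'(x_\omega)$. By Theorem \ref{main} we may assume that $r_i\sim\beta$ for all $i$. Let $m(n)$ be the least $m$ with $|r_{\omega|_m}|\leq\beta^{-n}$. Then $\beta^nr_{\omega|_{m(n)}}$ takes only finitely many values.

Put $g_n=g\circ f_{\omega|_{m(n)}}$. For $n=\lfloor t\rfloor$, let $\cF_t$ be generated by $\omega|_{m(n)}$, and let $Q_t=g_n(J)$. This localization is non-atomic, since the measures $\tau_t$ are uniformly bi-Lipschitz images of $\nu$.

Suppose that $x$ fails to be $\beta$-normal with positive probability. By \eqref{mme} there are $\delta>0$ and a set $\Omega_0$ of positive measure on which $\bd_t$ has a limit of entropy at most $1-2\delta$. Fix $0<\alpha<\dim(g'\nu)$, and let $\epsilon$ be given by Lemma \ref{chain}. Shrinking $\Omega_0$, we may assume that the law of $b$ on $\Omega_0$ gives mass $O(\rho^\alpha)$ to intervals of length $\rho$. By Proposition \ref{cuts} we may also assume that $\epsilon_k\leq\epsilon/2$ on $\Omega_0$, for some fixed $k$. For $n>k$ define
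$$a_n=T^{n-k}g_n(0),\quad B_n=\beta^{n-k}g_n'(0),\quad z_n=x_{\sigma^{m(n)}\omega},\quad X_n=\big(d_{n-k},\ \omega_{m(n)+1}\cdots\omega_{m(n+1)}\big).$$
For each $\omega\in\Omega_0$ choose a limit of $((X_{n+i})_{i\geq0},a_n,B_n,z_n,b)$ whose $\beta$-digit process has entropy at most $1-2\delta$. By the Jankov--von Neumann selection theorem, its law can be chosen measurably in $\omega$. Average these laws over $\Omega_0$, and denote the resulting variables by $((X_i)_{i\geq0},a,B,z,b)$. Let $Y=a+Bz$, and let $Y^\circ$ be the number whose $\beta$-digits are the first coordinates of $X_0,X_1,\dots$. We have the following.

\begin{enumerate}
\item[(i)] $z$ has law $\nu$ and is independent of $(a,B)$. Indeed, for continuous $\psi_1,\psi_2$ the process $\psi_1(a_n,B_n)\psi_2(z_n)$ is almost adapted, with conditional expectation $\psi_1(a_n,B_n)\int\psi_2\,d\nu$. By Lemma \ref{mart} the claim holds in each limit, and so it holds in their average.
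\item[(ii)] $B/b$ takes finitely many values, none of them $0$. So the law of $B$ gives mass $O(\rho^\alpha)$ to intervals of length $\rho$.
\item[(iii)] $Y=Y^\circ$ with probability at least $1-\epsilon/2$, since $T^{n-k}x=a_n+B_nz_n+o(1)$ along the $k$-good times.
\item[(iv)] $\dim_eY^\circ\leq1-2\delta$, by \eqref{dimh} and because entropy is affine under integral averages.
\item[(v)] The process $(X_i,b)$ is stationary, and $X_0^{L-1}$ determines $Y^\circ$ and $z$ up to $O(\beta^{-L})$.
\end{enumerate}

By (ii), (iii), (v) and Lemmas \ref{basic} and \ref{zero},
$$I(B;[Y]_L,[z]_L)\leq I(b;X_0^{L-1})+H([Y]_L\mid[Y^\circ]_L)+O(1)\leq\epsilon L/2+o(L).$$
So Lemma \ref{chain} gives $\dim_eY\geq1-\delta$. On the other hand, (iii) and (iv) give $\dim_eY\leq1-2\delta+\epsilon/2<1-\delta$. This contradiction proves the Theorem. \hfill$\Box$

\section{Proofs of the Corollaries}\label{pcor}
\noindent\textbf{Proof of Corollary \ref{cor} (1).} The assumption gives \eqref{nonres} for every $\beta$, so Theorem \ref{main} applies. For the remark on aperiodicity, suppose that all $\ln|\lambda_w|$ lie in $r\Z$ for some $r>0$. These numbers are, up to sign, the periodic sums of the derivative cocycle. By Liv\v{s}ic's theorem, $2\pi/r$ then belongs to the set $\Lambda_c$ of \cite{ARW}, so the cocycle is not aperiodic. \hfill$\Box$

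\medskip
\noindent\textbf{Proof of Corollary \ref{cor} (2).} By Theorem \ref{main} there is $q$ with $q\log|\lambda_w|\in\Z$ for all $w$. Fix a map of $\Phi$, and let $\phi$ be its Koenigs linearization, an analytic diffeomorphism defined on $J$. The IFS $\Phi'=\phi\circ\Phi\circ\phi^{-1}$ has the same multipliers as $\Phi$, and contains a map $z\mapsto rz$.

Let $f$ be a composition of maps of $\Phi'$ with $f(0)\neq0$. The fixed points $p_n$ of $z\mapsto r^nf(z)$ are non-zero and tend to $0$, and the corresponding multipliers are $r^nf'(p_n)$. So the convergent sequence $\log|f'(p_n)|$ lies in $\frac1q\Z$, and is eventually constant. By analyticity $f$ is affine. If $f\in\Phi'$ fixes $0$, choose $\tilde f\in\Phi'$ that does not. Then $\tilde f$ and $f\circ\tilde f$ are affine, and hence so is $f$.

Thus $\nu'=\phi\nu$ is self-similar, and $\dim\nu'>0$ by \cite[Proposition 2.2]{FL}. Suppose that $g=\phi^{-1}$ is not affine. Then $g'$ is locally bi-Lipschitz outside a finite set, so $\dim(g'\nu')>0$. Extending $g$ to a $C^1$ diffeomorphism of $\R$, Theorem \ref{nonlinear} shows that $\nu=g\nu'$ is pointwise $\beta$-normal, contrary to assumption. So $\phi$ is affine, and therefore every $f_i$ is affine, with $f_i'=\lambda_i\sim\beta$. \hfill$\Box$

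\medskip
\noindent\textbf{Proof of Corollary \ref{rudolph}.} By Theorem \ref{host}, applied to the $T_\theta$-ergodic components, $\mu$ is pointwise $\beta$-normal. Since $\mu$ is $T_\beta$-invariant, it equals the $\mu$-average of $\frac1N\sum_{n\leq N}\delta_{T_\beta^nx}$ for every $N$. Letting $N\to\infty$, we see that it is the Parry measure of $\beta$. In particular it is absolutely continuous, so it is also the Parry measure of $\theta$. \hfill$\Box$

\end{document}
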